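\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\kk}{\mathbf k}
\newcommand{\bL}{\mathbb L}
\newcommand{\bV}{\mathbb V}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Bun}{\mathcal{B}un}
\newcommand{\Conn}{\mathcal{C}onn}
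\newcommand{\cPic}{\mathcal{P}ic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\title[Motivic classes of moduli of Higgs $G$-bundles]{Motivic classes of moduli of Higgs $G$-bundles and prehomogeneous vector spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective curve and $G$ a split reductive group over a field of characteristic zero. We give a finite formula for the motivic class of the stack of semistable Higgs $G$-bundles on $X$ of any degree, and for that of the stack of $G$-bundles with connections. The terms are coefficients of truncated motivic zeta-functions of the prehomogeneous vector spaces attached to nilpotent orbits. Their multiplicities are read off from the Catalan arrangement of $G$. Over a finite field of large characteristic the same formula gives the volume of the stack of semistable Higgs bundles, and we evaluate its terms by a mass formula.

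The proof rests on a truncation procedure that replaces positivity of vector bundles, and on wall-crossing from Harder--Narasimhan filtrations to Jacobson--Morozov filtrations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $X$ be a smooth geometrically connected projective curve of genus $g$ over a field $\kk$. For finite $\kk$, Schiffmann~\cite{Sch} and Mozgovoy--Schiffmann~\cite{MS} counted semistable Higgs vector bundles on $X$; their answer was simplified by Mellit~\cite{Mel}. Fedorov, A.~Soibelman and Y.~Soibelman~\cite{FSS} obtained the motivic classes of the stacks of Higgs bundles and of connections in characteristic zero. All these formulas are sums over partitions. The first problem listed in~\cite[Sect.~1.7]{FSS} is to replace $\GL_r$ by an arbitrary reductive group $G$.

Two things go wrong for general $G$. The cited papers make their stacks bounded by imposing positivity on vector bundles, which has no meaning for a semisimple group. Also, centralizers of nilpotent elements may be disconnected, so ramified covers of $X$ enter the problem. In this paper we give a formula for all~$G$. Partitions are replaced by cells of a hyperplane arrangement, and the zeta-function of $X$ by zeta-functions of prehomogeneous vector spaces in the sense of Sato and Shintani~\cite{SS}.

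\subsection{Conventions}\label{sect:conv}
Let $G$ be a connected quasi-split reductive group over $\kk$ with a Borel pair $T\subset B$ and Lie algebra $\fg$. Root data are taken over $\bar\kk$. Put $\fa=X_*(T)\otimes\R$. Let $\Delta$ be the set of simple roots, and let $\varpi_\alpha$ be the fundamental weights, taken to vanish on the center. For $I\subset\Delta$ let $M_I$ be the standard Levi subgroup. Fix a representation $\bV$ of $G$ with finite kernel. Its trace form gives an inner product $(\,,)$ on $\fa$ and an invariant form on $\fg$; we use the same $\bV$ for subgroups of~$G$.

We work in either of two settings.
\begin{itemize}
\item[(M)] $\kk$ has characteristic zero, $[\cY]$ is the class of a stack or constructible set $\cY$ in the ring $\Mot(\kk)$ of~\cite{FSS}, and $\bL=[\A^1]$. No completion is needed. By~\cite[Sect.~2.6]{FSS}, relative classes may be compared on fibers over field-valued points, and a morphism that is an equivalence on such points preserves classes.
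\item[(F)] $\kk=\Fq$, $[\cY]$ is the volume of the groupoid $\cY(\Fq)$, and $\bL=q$. The characteristic exceeds a constant depending only on the root datum and the weights of $\bV$.
\end{itemize}

Non-split groups occur as centralizers even if $G$ is split, so our index sets carry Galois actions. A sum $\sum_i[\cY_i]$ means the class of the disjoint union, descended to $\kk$. Accordingly, coefficients are virtual Galois sets. In particular, $(-1)^{|\Delta-I|}$ stands for the alternating sum over $m$ of the sets of chains $I=I_0\subsetneq\dots\subsetneq I_m=\Delta$. For split groups all this has its usual meaning. In setting (F) one keeps only the Frobenius-fixed indices and chains.

\subsection{Moduli stacks of Higgs bundles and connections}
Let $L\supset T$ be a Levi subgroup. An $L$-bundle $E$ has a degree $d\in\pi_1(L)$. Its \emph{slope} $\mu(E)=\mu(d)\in\fa$ is the orthogonal projection of any lift of $d$ to the subspace where the roots of $L$ vanish. For $\lambda\in\fa$ let $L_\lambda$ be the centralizer of $\lambda$ in $L$. If $\lambda$ is dominant for $L$, a \emph{filtration} $f$ of $E$ of \emph{type} $\lambda$ is a reduction of $E$ to the parabolic subgroup of $L$ with roots $\alpha(\lambda)\ge0$. It defines subbundles $E(U)_{\ge w}$, $w\in\R$, in every associated vector bundle $E(U)$, and an $L_\lambda$-bundle $\gr_fE$. Put
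\[
 \deg f=(\lambda,\mu(\gr_fE))=\sum_ww\deg\gr_wE(\bV),\qquad\|f\|=\|\lambda\|,
\]
and $(\nu,f)=(\nu,\lambda)$ if $\nu\in\fa$ is central for $L$.

A Higgs $G$-bundle is a pair $(E,\Phi)$ with $\Phi\in H^0(X,E(\fg)\otimes\Omega_X)$. It is \emph{semistable} if $\deg f\le(\mu(E),f)$ whenever $\Phi$ takes values in $E(\fg)_{\ge0}$. Let $\cM^{ss}_{G,d}$ be the stack of semistable Higgs $G$-bundles of degree $d$, and let $\Conn_{G,d}$ be the stack of $G$-bundles of degree $d$ with a connection.

\subsection{The Catalan arrangement and Shintani stacks}\label{sect:cells}
Fix $I\subset\Delta$ and put $M=M_I$, $\fm=\Lie M$. The hyperplanes $\alpha=0$ and $\alpha=1$, where $\alpha$ runs over all roots of $M$, cut $\fa$ into relatively open polyhedra. We call those consisting of $M$-dominant points \emph{$I$-cells}. Write $\rho\le\sigma$ if $\rho\subset\bar\sigma$. In this case let $\sigma_\rho\supset\sigma$ be the cone defined by those equations and inequalities of $\sigma$ whose hyperplanes contain~$\rho$.

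For a cell $\sigma$ let $M_\sigma$ be the Levi subgroup of $M$ whose roots vanish on $\sigma$, and let $V_\sigma\subset\fm$ be the sum of the root spaces with $\alpha|_\sigma=1$. Let $h_\sigma$ be the point of the affine span of $\sigma$ closest to $0$, and let $\pr_\sigma$ be the orthogonal projection to the linear subspace parallel to $\sigma$. For $d'\in\pi_1(M_\sigma)$ and $t>0$ set
\[
 \lambda_t(\sigma,d')=h_\sigma+t^{-1}\pr_\sigma\mu(d'),\qquad
 e(\sigma,d')=\sum_{0<\alpha|_\sigma\le1}\bigl(g-1-\alpha(\mu(d'))\bigr),
\]
the sum being over roots of $M$. Thus $\lambda_t(\sigma,d')$ is the projection of $\mu(d')/t$ to the affine span of $\sigma$. For $\rho\le\sigma$ we denote the image of $d'$ in $\pi_1(M_\rho)$ again by $d'$.

Let $V_\sigma^\circ$ be the set of $v\in V_\sigma$ such that $v$ and $2h_\sigma$ are the nilpositive and the neutral element of an $\fsl_2$-triple in $\fm$; the zero triple is allowed. By Mal'cev's theorem this set is either empty or an open $M_\sigma$-orbit with reductive stabilizer $C_\sigma$. The \emph{Shintani stack} $\cZ_{\sigma,d'}$ classifies pairs $(E,s)$, where $E$ is an $M_\sigma$-bundle of degree $d'$ and $s\in H^0(X,E(V_\sigma))$, such that

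(i) $s$ lies generically in $V^\circ_\sigma$;

(ii) $\deg f\le(\pr_\sigma\mu(d'),f)$ for every filtration $f$ that is split, at the generic point of $X$, by a cocharacter fixing $s$.

\noindent Without (ii), the generating series of the volumes of these stacks would be the Sato--Shintani zeta-function of $(M_\sigma,V_\sigma)$ over $\kk(X)$. Condition (ii) is a truncation making the stacks of finite type. It is vacuous if $C_\sigma$ is finite.

\subsection{Explicit formulas for motivic classes}
Put
\[
 \Pi_I=\{\lambda\in\fa:\ \alpha(\lambda)\le1\text{ for all }\alpha\in\Delta,\ \varpi_\alpha(\lambda)>0\text{ for }\alpha\notin I\}.
\]
Fix a real number $\tau>0$ with $\tau\ge2g-2$. For an $I$-cell $\sigma$ and $d'\in\pi_1(M_\sigma)$ let $n_I(\sigma,d')=\sum(-1)^m$, where the sum is over the chains of $I$-cells $\sigma_0<\dots<\sigma_m\le\sigma$, $m\ge0$, such that
\begin{itemize}
\item[(a)] $\lambda_\tau(\sigma_0,d')\in\sigma_0\cap\Pi_I$ and $(\mu(d'),h_{\sigma_0})\le\tau\|h_{\sigma_0}\|^2$;
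\item[(b)] $\lambda_\tau(\sigma_i,d')\in(\sigma_i)_{\sigma_{i-1}}$ for $1\le i\le m$;
\item[(c)] $\lambda_t(\sigma,d')\in\sigma_{\sigma_m}$ for all large $t$.
\end{itemize}
For $d\in\pi_1(G)$ define
\begin{equation}\label{eq:J}
 J(G,d)=\sum_{I\subset\Delta}(-1)^{|\Delta-I|}\sum_{\sigma}\ \sum_{d'\mapsto d}n_I(\sigma,d')\,\bL^{e(\sigma,d')}\,[\cZ_{\sigma,d'}],
\end{equation}
where $\sigma$ runs over the $I$-cells. We will see that only finitely many terms are non-zero.

Now let $G$ be split, and let $\fc=\fg/\!/G$. For a point $y$ of $\fc$ let $G_y$ be the centralizer of the semisimple part of the Kostant section at $y$. It is a quasi-split form of a Levi subgroup. Let $J(G_y,d)$ be the sum of $J(G_y,d_y)$ over the elements $d_y\in\pi_1(G_y)$ with image $d$ and slope $\mu(d)$. Our main result is the following theorem.

\begin{theorem}\label{th:main}
Let $G$ be split and $d\in\pi_1(G)$. In both settings {\rm(M)} and {\rm(F)} we have
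\[
 [\cM^{ss}_{G,d}]=\bL^{(g-1)\dim G}\int_{y\in\fc}J(G_y,d).
\]
In setting {\rm(M)}, if $\mu(d)=0$, this is also the class of $\Conn_{G,d}$.
\end{theorem}

In setting (F) the integral is the sum over $\fc(\Fq)$. In setting (M) it means the following. The space $\fc$ is stratified by the quotients $\fz_I^\circ/W_I$. Here $I$ is taken up to the action of the Weyl group, $W_I$ is the stabilizer of the set $I$ in that group, and $\fz_I^\circ$ is the set of elements of $\fg$ with centralizer $M_I$. The group $W_I$ acts on $M_I$ by pinned automorphisms, and the $G_y$ are the corresponding twists. The integral over the stratum is obtained from $J(M_I,d)$ by replacing each $W_I$-stack $\cY$ in~\eqref{eq:J} with $(\fz_I^\circ\times\cY)/W_I$. For $\GL_r$ this plays the role of the power operation in~\cite[Sect.~3.8]{FSS}.

\begin{remark}
If $h_\sigma=0$, then $\cZ_{\sigma,d'}$ is the stack of semistable $M_\sigma$-bundles. Regular nilpotent orbits give covers of products of symmetric powers of $X$. For semisimple $G$, every even nilpotent orbit gives a vertex $\{h\}$, which occurs in~\eqref{eq:J} with $I=\Delta$ and $n_\Delta=1$ when $(\mu(d'),h)\le\tau\|h\|^2$. For the orbits $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$ the representations $V_\sigma$ are the ones parameterizing cubic, quartic and quintic rings. So the formula contains the stacks of covers of $X$ of degrees $3$, $4$ and $5$ studied in~\cite{Cha}.
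\end{remark}

\subsection{Bundles with nilpotent endomorphisms}
Call a $G$-bundle \emph{isoslopy} if, over an algebraically closed field, all its reductions to Levi subgroups have slope central in $G$. Let $\cE^{iso}_{G,d}$ classify pairs $(E,\theta)$ with $E$ isoslopy of degree $d$ and $\theta\in H^0(X,E(\fg))$. Let $\cE^{iso,nilp}_{G,d}$ be the locus where $\theta$ is nilpotent. Theorem~\ref{th:main} will be derived from the following statement.

\begin{theorem}\label{th:nilp}
For every quasi-split $G$ and every Galois-invariant $d\in\pi_1(G)$, the sum~\eqref{eq:J} is finite and $[\cE^{iso,nilp}_{G,d}]=J(G,d)$.
\end{theorem}

\subsection{Volumes of Shintani stacks}
In setting (F) we evaluate $[\cZ_{\sigma,d'}]$ in Theorem~\ref{th:mass}. The answer is a sum over $C_\sigma$-torsors on the generic point of $X$. Each torsor contributes local orbit counts, geometric series, and covolumes of adelic groups, which are given by Tamagawa numbers and Artin $L$-values. The torsors needed in~\eqref{eq:J} are unramified outside a divisor of degree at most $2\tau\max_\rho\|h_\rho\|^2$.

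\subsection{Relation with earlier work}
The route from Higgs fields to isoslopy bundles and then to nilpotent endomorphisms is that of~\cite{MS,FSS}. For $\GL_r$, Chaudouard~\cite{Chau} and Chaudouard--Laumon~\cite{CL} approached the count through the nilpotent part of the trace formula. Our signed sums are modeled on Arthur's truncation~\cite{Art} and on the formula of Laumon and Rapoport~\cite{LR}. The expectation that nilpotent terms of the trace formula are governed by prehomogeneous zeta-functions is due to Hoffmann~\cite{Hof}. For general $G$, Jakob and Yun~\cite{JY} expressed the number of absolutely indecomposable $G$-bundles through parabolic Higgs bundles, without evaluating either side in general.

Variation of stability for chains of vector bundles was used to compute motives in~\cite{GPHS}. Biquard, Collier, Garc\'\i a-Prada and Toledo~\cite{BCGT} related Hodge bundles to prehomogeneous spaces and suggested varying the parameter for general $G$; Lemma~\ref{lm:bound} contains a weak form of their Arakelov--Milnor inequality. Optimal filtrations go back to~\cite{Kem,Beh,HL}, the vanishing argument in Proposition~\ref{pr:strata} is adapted from~\cite{BP}, and Theorem~\ref{th:mass} is a truncated version of the expansion used by Saito~\cite{Sai}.

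\subsection{Further direction of work}
We do not simplify the motivic classes $[\cZ_{\sigma,d'}]$ further. In particular, we do not obtain closed formulas for Betti numbers. By Theorem~\ref{th:main}, the weight polynomial of $\cM^{ss}_{G,d}$ is determined by the equivariant weight polynomials of finitely many Shintani stacks, and computing these is the natural next problem. We also do not treat Higgs fields with poles.

\subsection{Plan of the paper}
Section~\ref{sect:filt} constructs the stratifications that we use. In Section~\ref{sect:trunc} we define truncated classes and reduce Theorem~\ref{th:main} to Theorem~\ref{th:nilp}. The latter is proved in Section~\ref{sect:wall}, which ends with an example. Section~\ref{sect:mass} contains the mass formula.

\section{Optimal filtrations}\label{sect:filt}
In this section $M=M_I$, and $L\subset M$ is a Levi subgroup containing $T$. Unless classes are being computed, bundles live on $X_K$ with $K$ algebraically closed.

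\subsection{Existence and uniqueness}
A filtration of an $L$-bundle $E$ is determined by its generic fiber. So the filtrations form the vector building of the generic automorphism group, and any two of them lie in a common apartment. The function $\deg$ is concave on each apartment. Indeed, choose a basis of the generic fiber of $E(\bV)$ adapted to the apartment. The degree of the subbundle spanned by a subset of this basis is a supermodular function of the subset, and $\deg$ is its piecewise linear (Lov\'asz) extension.

Let $U$ be a representation of $L$, let $\cL$ be a line bundle, and let $s$ be a section of $E(U)\otimes\cL$. For $c\in\R$ denote by $\cB_c(s)$ the convex set of filtrations for which $s$ takes values in $E(U)_{\ge c}$. For $f\in\cB_c(s)$ of type $\lambda$ we get a section $\gr s$ of $(\gr_fE)(U_c)\otimes\cL$, where $U_c$ is the eigenspace of $\lambda$. For $\nu\in\fa$ central in $L$, call $(E,s)$ \emph{$\nu$-semistable} if
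\[
 \deg f\le(\nu,f)\qquad\text{for all }f\in\cB_0(s).
\]

\begin{lemma}\label{lm:opt}
Let $t>0$ and $\cB_c(s)\ne\emptyset$. The function $\phi_t(f)=\deg f-t\|f\|^2/2$ attains its maximum on $\cB_c(s)$ at a unique point, the \emph{$t$-optimal filtration}. A filtration $f\in\cB_c(s)$ of type $\lambda$ is $t$-optimal if and only if $(\gr_fE,\gr s)$ is $t\lambda$-semistable.
\end{lemma}

\begin{proof}
Uniqueness follows from strict concavity. Write the type of $f$ as the sum of a central vector $\nu$ and a combination of fundamental coweights with coefficients $x_i\ge0$. Then $\deg f=(\nu,\mu(E))+\sum x_i\delta_i$, where the $\delta_i$ are degrees of reductions to maximal parabolic subgroups. These lie in a discrete set and are bounded above. Hence a maximizing sequence has bounded types. Passing to a subsequence, we may assume that the types converge to some $\lambda$ within one cell of the arrangement on which roots equal $0$ and weights of $U$ equal $c$. We may also assume that $\delta_i$ is constant whenever $x_i(\lambda)>0$. Any reduction from this subsequence, given the type $\lambda$, is then a maximizer.

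A segment issuing from $f$ begins with the refinements $f+\epsilon f'$, where $f'$ is a filtration of $\gr_fE$. For small $\epsilon>0$ these lie in $\cB_c(s)$ exactly when $f'\in\cB_0(\gr s)$. The derivative of $\phi_t$ along the segment is $\deg f'-t(\lambda,f')$, which gives the last assertion.
\end{proof}

\begin{remark}\label{rm:test}
Choose finitely many rational vectors generating all closed cones cut out by the roots of $L$ and the weights of $U$. If the type of $f\in\cB_0(s)$ moves within the closure of its cone, $f$ stays in $\cB_0(s)$ and its degree varies linearly. So semistability can be tested on filtrations of these finitely many types. Their degrees lie in a discrete set. Over a family of finite type, those of degree above a given bound form a family of finite type. Thus semistability is a constructible condition, independent of $K$. By uniqueness, the optimal filtration of a pair defined over a perfect field is defined over that field.
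\end{remark}

Taking $U=0$ and $t=1$ gives the Harder--Narasimhan filtration $f_E$. Denote its type by $b(E)$. The bundle $\gr_{f_E}E$ is semistable of slope $b(E)$. Bundles with bounded $b(E)$ form a stack of finite type, and semistable bundles form a bounded family up to central twists (see~\cite{Beh,HN}). Hence the Harder--Narasimhan slopes of $\gr_wE(\fm)$ differ from $w$ by a bounded amount. We fix a constant $A$, depending only on $X$, $G$ and $\bV$, with the following two properties.
\begin{itemize}
\item[(A1)] Every section of $E(\fm)$ or $E(\fm)\otimes\Omega_X$ takes values in the step $E(\fm)_{\ge-A}$ of~$f_E$.
\item[(A2)] Let $L=M$, $\alpha\in I$ and $\alpha(b(E))>A$. Let $\fn$ and $\fn^-$ be the nilradicals of the maximal parabolic subalgebra attached to $\alpha$ and of its opposite. On the associated $M_{I-\alpha}$-bundle, $\fn$ and $\fn\otimes\Omega_X$ have no $H^1$, while $\fn^-$ and $\fn^-\otimes\Omega_X$ have no $H^0$.
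\end{itemize}

\subsection{Jacobson--Morozov filtrations}
\begin{lemma}\label{lm:JM}
Let $L$ be the centralizer in $M$ of a subset $Y\subset\fa$. Let $N$ be a line bundle and let $\xi\ne0$ be a nilpotent section of $E(\fm)\otimes N$, which has a weight $w(\nu)$ for every $\nu\in Y$. Then $E$ has a filtration $f_\xi\ne0$ such that

(i) $\xi$ lies in $E(\fm)_{\ge1}$ and its centralizer lies in $E(\fm)_{\ge0}$;

(ii) $\deg f_\xi\ge-\|f_\xi\|^2\deg N$;

(iii) $(\nu,f_\xi)=w(\nu)\|f_\xi\|^2$ for $\nu\in Y$.
\end{lemma}

\begin{proof}
By the graded Jacobson--Morozov theorem over $K(X)$, the element $\xi$ belongs to an $\fsl_2$-triple whose neutral element $2h$ centralizes $Y$ and is given by a cocharacter (see~\cite{McN} for positive characteristic). Let $f_\xi$ be the filtration split by $h$. Part (i) is standard. For $j>0$ the map
\[
 \xi^{2j}:\gr_{-j}E(\bV)\to\gr_jE(\bV)\otimes N^{2j}
\]
is generically an isomorphism. Comparing degrees, multiplying by $j$ and summing gives (ii). Finally, $\nu-w(\nu)h$ centralizes the triple. So $h$ has trace zero on each of its eigenspaces in $\bV$, which is (iii).
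\end{proof}

\subsection{Classes of strata}
We use three kinds of data $(L,U,\cL,c)$:
\begin{equation}\label{eq:three}
 (M,\fm,\Omega_X,0),\qquad(M,\fm,\cO_X,1),\qquad(M_\rho,V_\rho,\cO_X,1),
\end{equation}
where $\rho$ is an $I$-cell. We take $t=1$ in the first case and $t\ge\tau$ in the other two. In the second case $s$ is assumed nilpotent, so $\cB_c(s)$ is always non-empty.

\begin{proposition}\label{pr:strata}
In each case, let $\lambda$ be $L$-dominant. Let $\cY$ be a constructible set of finite type of $t\lambda$-semistable pairs for $(L_\lambda,U_c)$ of a fixed degree. The pairs whose $t$-optimal filtration has type $\lambda$ and graded pair in $\cY$ form a constructible set of class
\[
 \bL^{\chi(U_{>c}\otimes\cL)-\chi(\fl_{>0})}[\cY].
\]
Here $\chi$ is the Euler characteristic of the associated vector bundle.
\end{proposition}

\begin{proof}
By Lemma~\ref{lm:opt} it suffices to compute the class of the stack of filtered pairs with a given graded pair $(E_0,s_0)\in\cY$. We build such a pair one weight at a time. At the weight $w>0$ the lifting problem is governed by the complex
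\[
 \cS_w=\bigl[E_0(\fl_w)\xrightarrow{[\,\cdot\,,s_0]}E_0(U_{c+w})\otimes\cL\bigr]
\]
in degrees $0$ and $1$. If $H^2(\cS_w)=0$, the stack of liftings is $H^1(\cS_w)/H^0(\cS_w)$, of class $\bL^{-\chi(\cS_w)}$, and the proposition follows.

Put $N=\Omega_X\otimes\cL^{-1}$. By Serre duality and the invariant form, a non-zero element of $H^2(\cS_w)^*$ is a section $\xi$ of $E_0(\fm)\otimes N$ of $\lambda$-weight $-(c+w)$ with $[s_0,\xi]=0$. In the third case it also has weight $-1$ for every point of $\rho$. Its weight is non-zero, so it is nilpotent. Lemma~\ref{lm:JM} gives a filtration $f_\xi\in\cB_0(s_0)$ of $E_0$, and semistability yields
\[
 -\|f_\xi\|^2\deg N\le\deg f_\xi\le t(\lambda,f_\xi)=-t(c+w)\|f_\xi\|^2.
\]
So $\deg N\ge t(c+w)$. This reads $0\ge w$ in the first case and $2g-2\ge t(1+w)$ in the others. Both are false.
\end{proof}

\section{Higgs bundles, connections, and bundles with nilpotent endomorphisms}\label{sect:trunc}
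Fix $d\in\pi_1(G)$. All bundles for Levi subgroups are assumed to have degree mapping to~$d$.

\subsection{Signed sums}
Call $I$ \emph{admissible} for $\lambda\in\fa$ if $\alpha(\lambda)\ge0$ for $\alpha\in I$ and $\varpi_\alpha(\lambda)>0$ for $\alpha\notin I$. For $r\ge0$ put $\Sigma_r(\lambda)=\{\alpha\in\Delta:\alpha(\lambda)>r\}$.

\begin{lemma}\label{lm:cancel}
(i) The vectors $\lambda$ with a given central component that have an admissible set and satisfy $\Sigma_r(\lambda)=\emptyset$ form a bounded set. For $r=0$ such a vector is central, and only $\Delta$ is admissible for it.

(ii) Suppose that $\Sigma=\Sigma_r(\lambda)\ne\emptyset$. Let classes $a_I$ be given for admissible $I$, with $a_I=a_{I-\Sigma}$ over the field of definition of $(\lambda,I)$. Then $\sum_I(-1)^{|\Delta-I|}a_I=0$.
\end{lemma}

\begin{proof}
For $\alpha\in I$, the weight $\varpi_\alpha$ is a non-negative combination of roots in $I$ and weights $\varpi_\beta$ with $\beta\notin I$. So if an admissible set exists, the non-central part of $\lambda$ is $\lambda'=\sum x_\alpha\alpha^\vee$ with all $x_\alpha=\varpi_\alpha(\lambda)\ge0$. Now $\|\lambda'\|^2=\sum x_\alpha(\alpha^\vee,\lambda)$, and $(\alpha^\vee,\lambda)$ is a positive multiple of $\alpha(\lambda)$. This gives (i).

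If $\alpha(\lambda)>0$, then $x_\alpha>0$. Hence adding or removing elements of $\Sigma$ preserves admissibility. It remains to see that the sum of $(-1)^{|\Delta-I|}$ over the sets with given $I-\Sigma$ vanishes. A virtual Galois set vanishes if its number of fixed points under every open subgroup does. For a given subgroup this number is a sum over stable sets $I$, with sign given by the parity of the number of orbits in $\Delta-I$. Adding or removing one orbit in $\Sigma$ cancels the terms in pairs.
\end{proof}

\subsection{Truncated classes}
Let $\cX_I$ be one of the following stacks: Higgs $M_I$-bundles; $M_I$-bundles with a section of the adjoint bundle; $M_I$-bundles with a nilpotent such section. For a constructible set $\cY\subset\cX_I$ of finite type put $\langle\cY\rangle=\bL^{(1-g)\dim M_I}[\cY]$ in the first case and $\langle\cY\rangle=[\cY]$ in the others. For $x\in\cX_I$ let $b(x)$ and $\mu(x)$ refer to the underlying bundle.

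Let $\alpha\in I$. By (A2), on the locus $\alpha(b)>A$ the section preserves the reduction to the maximal parabolic subgroup. We get a map $\gr_\alpha$ from this locus to the locus $\alpha(b)>A$ in $\cX_{I-\alpha}$, which preserves $b$. By the vanishing of $H^1$, its fibers have class $\bL^{(2g-2)\dim\fn}$ in the first case and $1$ in the others. Hence
\begin{equation}\label{eq:gr}
 \langle\gr_\alpha^{-1}\cY\rangle=\langle\cY\rangle.
\end{equation}

A \emph{height} is a Galois-equivariant collection of constructible functions $\nu:\cX_I\to\fa$ such that
\begin{itemize}
\item[(H1)] $\nu-b$ is bounded;
\item[(H2)] $\nu=\nu\circ\gr_\alpha$ wherever $\alpha(b)$ is large enough.
\end{itemize}

\begin{proposition}\label{pr:trunc}
Let $\nu$ be a height and let $D\subset\fa$ be a large enough ball centered at $0$. Then
\[
 S(\cX)=\sum_I(-1)^{|\Delta-I|}\bigl\langle\{x\in\cX_I:\nu(x)\in D,\ \varpi_\alpha(\mu(x))>0\text{ for }\alpha\notin I\}\bigr\rangle
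\]
depends neither on $\nu$ nor on $D$.
\end{proposition}

\begin{proof}
The sets are of finite type by (H1). Split them according to the value of $b$. The condition on $\mu(x)$ says that $I$ is admissible for $b$. Fix a large $r$. By~\eqref{eq:gr}, (H2) and Lemma~\ref{lm:cancel}(ii), the values with $\Sigma_r(b)\ne\emptyset$ contribute zero. The remaining values are bounded by Lemma~\ref{lm:cancel}(i), so for them the condition $\nu(x)\in D$ is automatic when $D$ is large. What is left involves only $r$, and the same $r$ serves for any two heights.
\end{proof}

Denote the three classes $S(\cX)$ by $S^{Higgs}$, $S^{end}$ and $S^{nilp}$. The function $b$ is a height, and $h^0(E(\fm)\otimes\Omega_X)=h^0(E(\fm))+(g-1)\dim M$. Therefore
\begin{equation}\label{eq:Serre}
 S^{Higgs}=S^{end}.
\end{equation}

\subsection{Heights given by optimal filtrations}
\begin{lemma}\label{lm:optheight}
In the first two cases of~\eqref{eq:three}, $t$ times the type of the $t$-optimal filtration is a height.
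\end{lemma}

\begin{proof}
Let $f^*$ be $t$ times the optimal filtration of $(E,s)$. It maximizes $\phi_1$ on $\cB_{tc}(s)$. Since $f_E$ maximizes $\phi_1$ on the whole building, strong concavity gives
\[
 \phi_1(f^*)\le\phi_1(f_E)-\operatorname{dist}(f^*,f_E)^2/2.
\]
So this distance is bounded if we find $f\in\cB_{tc}(s)$ with $\phi_1(f_E)-\phi_1(f)$ bounded.

Fix a large $r$. Let $b'$ be the projection of $b=b(E)$ to the subspace on which the roots $\alpha\in I$ with $\alpha(b)\le r$ vanish. Then $b-b'$ is bounded, and $\alpha(b')\ge\alpha(b)>r$ for the other $\alpha\in I$. Let $f'$ be the coarsening of $f_E$ of type $b'$. We have $\phi_1(f_E)-\phi_1(f')=\|b-b'\|^2/2$, and $f'\in\cB_0(s)$ by (A2). If $c=0$ or $\gr s=0$, take $f=f'$. Otherwise $\gr s$ is a non-zero nilpotent section of the adjoint bundle of $\gr_{f'}E$, and we take $f=f'+tf_{\gr s}$. Jacobson--Morozov filtrations have finitely many types, so for large $r$ this is a filtration in $\cB_t(s)$. By Lemma~\ref{lm:JM}(ii),(iii) we have $\phi_1(f)\ge\phi_1(f')-t^2\|f_{\gr s}\|^2/2$. This proves (H1).

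Let $\alpha(b)$ be large. Consider the filtrations of $E$ that refine its reduction to the maximal parabolic subgroup and have all weights on $\fn$ greater than $tc$. They correspond bijectively to the filtrations of $\gr_\alpha E$ with the same condition on $\fn$. The bijection preserves $\phi_1$ and membership in $\cB_{tc}$. By the bound on distances, the maximizers for both $(E,s)$ and $\gr_\alpha(E,s)$ are of this kind. So they correspond, which is (H2).
\end{proof}

\begin{proposition}\label{pr:Higgs}
We have $S^{Higgs}=\bL^{(1-g)\dim G}[\cM^{ss}_{G,d}]$.
\end{proposition}

\begin{proof}
Use the height of Lemma~\ref{lm:optheight}. By Proposition~\ref{pr:strata}, the normalized class of the locus $\nu=\lambda$ in $\cX_I$ equals the normalized class of the stack of semistable Higgs $(M_I)_\lambda$-bundles of slope $\lambda$. It depends only on $I-\Sigma_0(\lambda)$, and it enters $S^{Higgs}$ when $I$ is admissible for $\lambda$. By Lemma~\ref{lm:cancel} only $\lambda=\mu(d)$, $I=\Delta$ survives.
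\end{proof}

For an $I$-cell $\sigma$ and $d'\in\pi_1(M_\sigma)$, let $\cC^t_{\sigma,d'}$ classify the $t\lambda_t(\sigma,d')$-semistable pairs $(E,s)$, where $E$ is an $M_\sigma$-bundle of degree $d'$ and $s\in H^0(E(V_\sigma))$. Suppose that such a pair is $t\lambda$-semistable for some $\lambda$ in the affine span of $\sigma$. Testing on the central filtrations parallel to $\sigma$ shows that $\lambda=\lambda_t(\sigma,d')$.

\begin{proposition}\label{pr:Snilp}
We have
\[
 S^{nilp}=\sum_I(-1)^{|\Delta-I|}\sum_{\rho,d'}\bL^{e(\rho,d')}[\cC^\tau_{\rho,d'}],
\]
where the inner sum is over $I$-cells $\rho$ and $d'\mapsto d$ with $\lambda_\tau(\rho,d')\in\rho\cap\Pi_I$.
\end{proposition}

\begin{proof}
Use the height of Lemma~\ref{lm:optheight} with $t=\tau$. By Proposition~\ref{pr:strata} and Riemann--Roch, the locus in $\cX_I$ where the optimal filtration has type $\lambda\in\rho$ has class $\sum\bL^{e(\rho,d')}[\cC^\tau_{\rho,d'}]$, summed over $d'$ with $\lambda_\tau(\rho,d')=\lambda$. This expression involves only the roots of $M_I$ with $0\le\alpha(\lambda)\le1$. So it depends only on $I-\Sigma_1(\lambda)$. Apply Lemma~\ref{lm:cancel} with $r=1$.
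\end{proof}

\subsection{Isoslopy bundles}
\begin{proposition}\label{pr:iso}
We have $S^{end}=[\cE^{iso}_{G,d}]$ and $S^{nilp}=[\cE^{iso,nilp}_{G,d}]$.
\end{proposition}

\begin{proof}
Let $E$ be an $M_I$-bundle over an algebraically closed field. The group $\Aut E$ is smooth (for setting (F) see~\cite[Sect.~1.3]{JY}), with Lie algebra $H^0(E(\fm))$. A maximal torus of $\Aut E$ determines a minimal Levi reduction $E'$ of $E$. The slope of $E'$ is a rational cocharacter $\nu_E$ of this torus, namely the vector dual to the linear form $\deg$. Its type $\nu(E)$ is a constructible function of $E$. It is central exactly when $E$ is isoslopy.

This function is a height. The filtration $f_E$ is invariant under the torus, so it comes from $f_{E'}$. The simple roots of the structure group of $E'$ are bounded on $b(E')$, since otherwise $E'$ would split further by (A2). This gives (H1). If $\alpha(b(E))>A$, then $E$ is induced from $\gr_\alpha E$, which gives (H2).

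Let $\lambda=\nu(E)$. The cocharacter $\nu_E$ is fixed by the normalizer of the torus, so it is central modulo the unipotent radical of $\Aut E$. Thus the sum $\fu$ of its non-zero weight spaces in $H^0(E(\fm))$ lies in the Lie algebra of that radical. The isoslopy reductions $E_\lambda$ of $E$ to $(M_I)_\lambda$ of slope $\lambda$ correspond to the conjugates of $\nu_E$. They form a homogeneous space of the radical, hence an affine space of dimension $\dim\fu$ over any perfect field of definition of $E$. On the other hand,
\[
 H^0(E(\fm))=\Lie\Aut E_\lambda\oplus\fu,
\]
and a section is nilpotent if and only if its first component is. Comparing fibers over the stack of $M_I$-bundles, we see that the locus $\nu=\lambda$ in $\cX_I$ has the same class as the set of isoslopy $(M_I)_\lambda$-bundles of slope $\lambda$ with a section of the same kind. We conclude as in Proposition~\ref{pr:Higgs}.
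\end{proof}

\subsection{Derivation of Theorem~\ref{th:main} from Theorem~\ref{th:nilp}}
By~\eqref{eq:Serre} and Propositions~\ref{pr:Higgs} and~\ref{pr:iso},
\[
 [\cM^{ss}_{G,d}]=\bL^{(g-1)\dim G}[\cE^{iso}_{G,d}].
\]
In characteristic zero, a $G$-bundle admits a connection if and only if all its Levi reductions have slope zero~\cite{AB}. The connections then form an affine space over $H^0(E(\fg)\otimes\Omega_X)$. So for $\mu(d)=0$ the right hand side is also $[\Conn_{G,d}]$.

Invariant polynomials of $\theta\in H^0(E(\fg))$ are constant on $X$, which gives a map $\cE^{iso}_{G,d}\to\fc$. Let $\theta=\theta_s+\theta_n$ be the Jordan decomposition of an element over $y$. Giving $\theta_s$ amounts to giving a reduction $E_y$ of $E$ to $G_y$, and $\theta_n$ is a nilpotent section of the adjoint bundle of $E_y$. A maximal torus of $\Aut E$ whose Lie algebra contains $\theta_s$ is a maximal torus of $\Aut E_y$. Hence $E$ is isoslopy if and only if $E_y$ is isoslopy of slope $\mu(d)$. By Theorem~\ref{th:nilp} over the residue field of $y$, the fiber over $y$ has class $J(G_y,d)$. Integrating over $\fc$ gives the theorem.\qed

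\section{Wall-crossing and proof of Theorem~\ref{th:nilp}}\label{sect:wall}
In this section $I$ is fixed, and all parameters $t$ are at least $\tau$.

\subsection{Boundedness}
\begin{lemma}\label{lm:bound}
Let $(E,s)\in\cC^t_{\sigma,d'}$, $\mu=\mu(d')$ and $h=h_\sigma$. Then
\[
 -A\|h\|^2\le(\mu,h)\le t\|h\|^2,\qquad\|b(E)-\pr_\sigma\mu+Ah\|\le(t+A)\|h\|.
\]
So if $t$ and $\pr_\sigma\mu$ are bounded, these pairs form a family of finite type, and only finitely many $d'$ occur.
\end{lemma}

\begin{proof}
The vector $h$ is central in $M_\sigma$ and acts on $V_\sigma$ with weight $1$. Testing on $h$ gives $(\mu,h)\le t\|h\|^2$. By (A1) the filtration $f=f_E-\pr_\sigma\mu+Ah$ lies in $\cB_0(s)$. Its type $v$ satisfies $\pr_\sigma v=0$, and $\deg f=(b(E),v)=\|v\|^2-A(h,v)$. Semistability gives $\|v\|^2\le(t+A)(h,v)$. Since $(h,v)=(\mu,h)+A\|h\|^2$, the remaining inequalities follow.
\end{proof}

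\subsection{Crossing one wall}
Fix a cell $\sigma$ and $d'\in\pi_1(M_\sigma)$. Define matrices indexed by pairs $\rho\le\rho'$ of faces of $\sigma$, with entries $0$ and $1$, by
\begin{align*}
 \Theta_t(\rho,\rho')=1&\iff\lambda_t(\rho',d')\in\rho'_\rho,\\
 \Lambda_{t_0,t}(\rho,\rho')=1&\iff\Theta_t(\rho,\rho')=1\text{ and }\lambda_{t_0}(\rho',d')=\lambda_{t_0}(\rho,d').
\end{align*}
They are unitriangular, and $\Theta_t$ has finitely many jumps. For $t$ close to $t_0$,
\begin{equation}\label{eq:Theta}
 \Theta_t=\Theta_{t_0}\Lambda_{t_0,t}.
\end{equation}
Indeed, $\lambda_t(\rho',d')\in\rho'_\rho$ if and only if $\lambda_{t_0}(\rho',d')$ lies in a face $\rho''_\rho$ of this cone and $\lambda_t(\rho',d')\in\rho'_{\rho''}$. The face is unique, and a point $\lambda_{t_0}(\rho',d')$ in the affine span of $\rho''$ equals $\lambda_{t_0}(\rho'',d')$. By uniqueness, \eqref{eq:Theta} also holds on the poset of faces fixed by any Galois subgroup. So the matrix identities below are identities of virtual Galois sets.

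\begin{lemma}\label{lm:wall}
Fix $\rho$, $d_0\in\pi_1(M_\rho)$ and $t_0$. For $t$ close enough to $t_0$,
\[
 [\cC^{t_0}_{\rho,d_0}]=\sum_{\sigma\ge\rho}\ \sum_{d'\mapsto d_0}\Lambda_{t_0,t}(\rho,\sigma)\,\bL^{e(\sigma,d')-e(\rho,d_0)}[\cC^t_{\sigma,d'}].
\]
The terms are the classes of the strata of a finite stratification, and the stratum with $\sigma=\rho$ is $\cC^t_{\rho,d_0}$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{pr:strata} in the third case. The $M_\rho$-dominant chamber is the disjoint union of the cones $\sigma_\rho$. So the strata of the stack of all pairs of degree $d_0$ are indexed by $(\sigma,d')$ with $\Theta_t(\rho,\sigma)=1$, and their classes are those displayed. Put $\lambda_0=\lambda_{t_0}(\rho,d_0)$. A pair lies in $\cC^{t_0}_{\rho,d_0}$ exactly when the central filtration $\lambda_0$ is $t_0$-optimal. We must show that this happens exactly on the strata with $\lambda_{t_0}(\sigma,d')=\lambda_0$.

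Suppose that $\lambda_0$ is $t_0$-optimal, and let $f$ be $t$-optimal. Strong concavity of $\phi_{t_0}$ and the inequality $\phi_t(f)\ge\phi_t(\lambda_0)$ give
\[
 t_0\|f-\lambda_0\|^2\le(t_0-t)(\|f\|^2-\|\lambda_0\|^2).
\]
So the type $\lambda_t(\sigma,d')$ of $f$ tends to $\lambda_0$ uniformly as $t\to t_0$. By Lemma~\ref{lm:bound} only finitely many $(\sigma,d')$ can occur. Hence $\lambda_{t_0}(\sigma,d')=\lambda_0$ once $t$ is close to $t_0$.

Conversely, suppose that $\lambda_{t_0}(\sigma,d')=\lambda_0$; again only finitely many non-empty strata occur. By Remark~\ref{rm:test}, the set $\cC^t_{\sigma,d'}$ changes only at a discrete set of values of $t$. So for $t$ close to $t_0$ the graded pair stays semistable for all $t'$ strictly between $t$ and $t_0$. The same reduction, with type $\lambda_{t'}(\sigma,d')$, is then $t'$-optimal. Letting $t'\to t_0$ shows that $\lambda_0$ is $t_0$-optimal.
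\end{proof}

If $\rho<\sigma$ and $\Lambda_{t_0,t}(\rho,\sigma)=1$, then for $\mu=\mu(d')$ we have
\begin{equation}\label{eq:step}
 h_\rho\ne h_\sigma,\qquad\pr_\sigma\mu-\pr_\rho\mu=t_0(h_\rho-h_\sigma).
\end{equation}
The equality is the definition. If $h_\rho=h_\sigma$, it would put $\lambda_t(\sigma,d')$ in the affine span of $\rho$, which does not meet $\sigma_\rho$. The vector $h_\rho-h_\sigma$ is parallel to $\sigma$ and orthogonal to $\rho$, so~\eqref{eq:step} implies
\begin{equation}\label{eq:energy}
 (\mu,h_\rho)=(\mu,h_\sigma)+t_0\|h_\rho-h_\sigma\|^2.
\end{equation}

\subsection{The last chamber}
\begin{proposition}\label{pr:last}
We have $\cC^t_{\rho,d_0}=\cZ_{\rho,d_0}$ for $t>t_1$, where $t_1$ depends only on $X$, $G$, $\bV$, $\tau$ and an upper bound for $(\mu(d_0),h_\rho)$.
\end{proposition}

\begin{proof}
If $\cC^t_{\rho,d_0}$ is not constant near $t_0$, Lemma~\ref{lm:wall} provides a non-empty stratum with $\sigma>\rho$. Then~\eqref{eq:energy} and the lower bound for $(\mu,h_\sigma)$ in Lemma~\ref{lm:bound} bound $t_0$. So $\cC^t_{\rho,d_0}$ is constant for $t>t_1$.

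Write $h=h_\rho$. By Remark~\ref{rm:test}, a pair $(E,s)$ is semistable for all large $t$ if and only if, for all $f\in\cB_0(s)$,
\begin{equation}\label{eq:infty}
 (h,f)\ge0,\qquad\text{and}\qquad(h,f)=0\ \Longrightarrow\ \deg f\le(\pr_\rho\mu(d_0),f).
\end{equation}
Assume the first condition. If $s=0$, taking $f=-h$ gives $h=0$. Otherwise apply Lemma~\ref{lm:JM} to $s$, with $Y$ the affine span of $\rho$. Then $f_s-h\in\cB_0(s)$, and part (iii) gives $(h,f_s-h)=-\|f_s-h\|^2$. Hence $f_s=h$. In both cases $s$ is generically in $V_\rho^\circ$.

Conversely, let $s$ be generically in $V_\rho^\circ$. Grade $\bV$ by $h$ and define the \emph{discriminant}
\[
 \operatorname{disc}(v)=\prod_{j>0}\det(v^{2j}:\bV_{-j}\to\bV_j)^{2j},\qquad v\in V_\rho.
\]
It is a relative invariant of weight $2(h,\cdot)$ that does not vanish on $V_\rho^\circ$. Non-vanishing at $s$ implies the first condition in~\eqref{eq:infty}. With the previous paragraph, this also shows that $V^\circ_\rho=\{\operatorname{disc}\ne0\}$. Moreover, $(h,f)=0$ if and only if $\operatorname{disc}(\gr_fs)\ne0$. In that case $\gr_fs$ lies in the open orbit, so its bracket with the Lie algebra of the unipotent radical of $f$ is all of $(V_\rho)_{>0}$. Solving linear equations weight by weight, we can change a generic splitting of $f$ so that it fixes $s$. Thus the second condition in~\eqref{eq:infty} is condition (ii) of Section~\ref{sect:cells}.
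\end{proof}

\subsection{Proof of Theorem~\ref{th:nilp}}
Put $\Gamma_t=\Theta_\tau^{-1}\Theta_t$. By~\eqref{eq:Theta} we have $\Gamma_t=\Gamma_{t_0}\Lambda_{t_0,t}$ for $t$ close to $t_0$. So $\Gamma_t$ is a finite product of matrices $\Lambda$ and their inverses. Consequently, if $\Gamma_t(\rho,\sigma)\ne0$, then $\rho$ and $\sigma$ are joined by a chain of cells in which each step satisfies~\eqref{eq:step} for some $t_0\ge\tau$.

Let $\cS$ be the set of triples $(\rho,\sigma,d')$ with the following properties: $d'$ maps to $d$; the cell $\sigma_0=\rho$ satisfies condition (a); the cells $\rho$ and $\sigma$ are joined by such a chain; and $\cC^t_{\sigma,d'}\ne\emptyset$ for some $t$.

The set $\cS$ is finite. By (a) and Lemma~\ref{lm:cancel}(i), the vector $\pr_\rho\mu(d')$ is bounded and $(\mu(d'),h_\rho)$ is bounded above. Adding~\eqref{eq:energy} along the chain and using Lemma~\ref{lm:bound}, we bound all the parameters $t_0$ of the chain, as well as $(\mu(d'),h_\sigma)$. By~\eqref{eq:step}, $\pr_\sigma\mu(d')$ is bounded. By Proposition~\ref{pr:last}, the value of $t$ with $\cC^t_{\sigma,d'}\ne\emptyset$ may be taken bounded. Now Lemma~\ref{lm:bound} leaves finitely many $d'$.

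Consider the finite sum
\[
 \Psi(t)=\sum_{(\rho,\sigma,d')\in\cS}\Gamma_t(\rho,\sigma)\,\bL^{e(\sigma,d')}[\cC^t_{\sigma,d'}].
\]
For $t$ close to $t_0$ substitute $\Gamma_t(\rho,\sigma)=\sum_{\rho'}\Gamma_{t_0}(\rho,\rho')\Lambda_{t_0,t}(\rho',\sigma)$, and group the terms by $\rho$, $\rho'$ and the image of $d'$ in $\pi_1(M_{\rho'})$. If $\Gamma_{t_0}(\rho,\rho')\ne0$, every non-empty stratum in Lemma~\ref{lm:wall} for $\rho'$ gives an element of $\cS$. That lemma therefore gives $\Psi(t)=\Psi(t_0)$. So $\Psi$ is constant on $[\tau,\infty)$.

Since $\Gamma_\tau=1$, the value $\Psi(\tau)$ is the inner sum in Proposition~\ref{pr:Snilp}; by Lemma~\ref{lm:bound}, the inequality in (a) removes only empty terms. For large $t$, Proposition~\ref{pr:last} replaces $\cC^t$ by $\cZ$. Expanding $\Theta_\tau^{-1}=\sum_m(1-\Theta_\tau)^m$ turns the sum of $\Gamma_t(\rho,\sigma)$ over the cells $\rho$ satisfying (a) into $n_I(\sigma,d')$. Hence~\eqref{eq:J} is finite and $S^{nilp}=J(G,d)$. Proposition~\ref{pr:iso} completes the proof.\qed

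\subsection{Example: the group $\PGL_2$}
Let $g\ge1$ and $\tau=2g-3/2$. Use the positive root as the coordinate on $\fa$, so that the degree of a $T$-bundle is an integer $m$, and $d\in\Z/2$. For $I=\Delta$ the cells are $\{0\}$, $(0,1)$, $\{1\}$ and $(1,\infty)$. The Shintani stacks are $\Bun^{ss}_{G,d}$ for $\{0\}$, the symmetric power $X^{(m)}$ for $\{1\}$, and the Picard stack $\cPic^m$ for the intervals. For $I=\emptyset$ there is one cell, again with stack $\cPic^m$. Formula~\eqref{eq:J} becomes
\[
 J(G,d)=[\Bun^{ss}_{G,d}]+\sum_{0\le m\le2g-2}\bL^{g-1-m}[X^{(m)}]+\sum_{0<m\le2g-2}(\bL^{g-1-m}-1)[\cPic^m],
\]
where $m\equiv d\pmod2$. By Serre duality, the two terms with a given $m>0$ add up to $[X^{(2g-2-m)}]$. For odd $d$ only $y=0$ contributes to the integral, and we get
\[
 [\cM^{ss}_{G,1}]=\bL^{3g-3}\Bigl([\Bun^{ss}_{G,1}]+[X^{(1)}]+[X^{(3)}]+\dots+[X^{(2g-3)}]\Bigr).
\]
This agrees with Hitchin's description~\cite{Hit} of the fixed points of the scaling action.

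\section{Volumes of Shintani stacks}\label{sect:mass}
In this section we work in setting (F). Let $F=\Fq(X)$, with completions $F_x$ and ring of adeles $\A_F$. Fix a Frobenius-invariant pair $(\sigma,d')$ with $V_\sigma^\circ\ne\emptyset$. By Lang's theorem $V^\circ_\sigma$ has a rational point; let $C$ be its stabilizer.

\subsection{The mass formula}
The generic fibers of pairs satisfying condition (i) of Section~\ref{sect:cells} are classified by $\xi\in H^1(F,C)$. The automorphism group of $\xi$ is the twist $C_\xi$; let $H_\xi$ be its identity component. Let $\mathbf X_{\xi,x}$ be the set of extensions of $\xi|_{F_x}$ to a pair over the formal disc at $x$. The extensions of $\xi$ to $X$ form a restricted product $\mathbf X_\xi$ of these sets, on which $H_\xi(\A_F)$ acts. Let $\mathbf X_{\xi,d'}$ be the subset of degree $d'$. The discriminant of its elements vanishes on a divisor of degree $2(h_\sigma,\mu(d'))$, outside of which $\xi$ is unramified.

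For $\gamma\in\mathbf X_{\xi,d'}$ consider the concave function
\[
 \psi_\gamma(f)=\deg f-(\pr_\sigma\mu(d'),f)
\]
on the vector building of $H_\xi$ over $F$. For an $F$-parabolic subgroup $Q\subset H_\xi$ put $\beta_Q(\gamma)=1$ if $\psi_\gamma\le0$ on the closed facet of $Q$, central directions included, and $\beta_Q(\gamma)=0$ otherwise. Let $r(Q)$ be the dimension of this facet, and set
\[
 \epsilon_Q(\gamma)=\sum_{Q'\supset Q}(-1)^{r(Q)-r(Q')}\beta_{Q'}(\gamma).
\]
Let $Q^0\subset Q(\A_F)$ be the unimodular subgroup of elements that preserve the degree in $\pi_1(M_\sigma)$ and on which all $F$-characters of $Q$ have norm one. Write $Q^0_\gamma$ for the stabilizer of $\gamma$.

\begin{theorem}\label{th:mass}
We have
\[
 [\cZ_{\sigma,d'}]=\sum_{\xi\in H^1(F,C)}\frac1{[C_\xi(F):H_\xi(F)]}\sum_Q\ \sum_{\gamma\in Q^0\backslash\mathbf X_{\xi,d'}}\epsilon_Q(\gamma)\frac{\vol(Q(F)\backslash Q^0)}{\vol(Q^0_\gamma)},
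\]
where $Q$ runs over the conjugacy classes of $F$-parabolic subgroups of $H_\xi$. Only finitely many $\xi$ contribute, and the innermost sums converge absolutely.
\end{theorem}

\begin{proof}
As in Lemma~\ref{lm:opt}, a pair violating condition (ii) has a unique optimal violating filtration, which is then rational. So $\gamma$ lies in $\cZ_{\sigma,d'}$ if and only if $\psi_\gamma\le0$ everywhere.

Subdivide the building $H_\xi(F)$-equivariantly into simplicial cones on which the roots of $M_\sigma$ have constant sign. Then $\psi_\gamma$ is linear on each cone. Call a cone \emph{positive} if $\psi_\gamma>0$ on all its rays; the zero cone is positive. There are finitely many positive cones, because a bundle over a finite field has finitely many filtrations of a given type with degree above a given bound. The convex set $\{\psi_\gamma>0\}$ retracts onto the union of the non-zero positive cones, and the same holds within every closed facet. So $\sum(-1)^{\dim R}$, taken over all positive cones $R$, is $1$ if $\gamma\in\cZ_{\sigma,d'}$ and $0$ otherwise. Taken over the positive cones in the closed facet of $Q$, it is $\beta_Q(\gamma)$. By M\"obius inversion the sum over the open facet is $\epsilon_Q(\gamma)$. Thus the indicator function of $\cZ_{\sigma,d'}$ is the sum of $\epsilon_Q$ over all $F$-parabolic subgroups $Q$.

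We sum this identity over the groupoid $C_\xi(F)\backslash\mathbf X_{\xi,d'}$ and unfold. Translation by $u\in Q(\A_F)$ adds a linear form $a(u)$ to $\deg$ on the facet of $Q$, and $a(u)=0$ for $u\in Q^0$. So $\epsilon_Q$ is $Q^0$-invariant. The groupoid $Q(F)\backslash Q^0\gamma$ has volume $\vol(Q(F)\backslash Q^0)/\vol(Q^0_\gamma)$. This gives the formula once convergence is known. Only finitely many $\xi$ contribute because $\cZ_{\sigma,d'}$ is of finite type.

Integral points of $V_\sigma(F_x)$ with discriminant of bounded valuation form a compact set, on which the integral points of $M_\sigma$ have open orbits. So $H_\xi(F_x)$ has finitely many orbits of bounded discriminant on $\mathbf X_{\xi,x}$. For almost all $x$ it has exactly one orbit of unit discriminant. Since $Q(\A_F)\backslash H_\xi(\A_F)$ is compact, $\mathbf X_{\xi,d'}$ meets finitely many $Q(\A_F)$-orbits.

On one such orbit the sum runs over a subset of a lattice of linear forms $a$. The volume of the stabilizer is proportional to $q^{\langle2\rho_Q,a\rangle}$, where $2\rho_Q$ is the sum of the roots in the unipotent radical of $Q$. If $\epsilon_Q\ne0$, then $\beta_{H_\xi}=1$, which bounds the central part of $a$. Also $a$ is then bounded below on each fundamental coweight of the facet. Indeed, otherwise $\psi_\gamma$ decreases in that direction everywhere on the facet, and the terms of $\epsilon_Q$ cancel in pairs. As $2\rho_Q$ is a positive combination of the fundamental weights, the sum is dominated by a convergent geometric series.
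\end{proof}

\begin{remark}
The ratios of volumes are products of local indices, a Tamagawa number, and special values of the Artin $L$-functions attached to the Levi quotient of $Q$; see~\cite{GL}. If $C$ is finite, only $Q=1$ occurs, and the theorem becomes
\[
 \sum_{d'}[\cZ_{\sigma,d'}]\,z^{2(h_\sigma,\mu(d'))}=\sum_{\xi\in H^1(F,C)}\frac1{|C_\xi(F)|}\prod_x\ \sum_{\gamma\in\mathbf X_{\xi,x}}z^{\deg x\cdot\val_x\operatorname{disc}(\gamma)}.
\]
For the regular nilpotent orbit of an adjoint group, $C$ is trivial and the right hand side is a product of zeta-functions of $X$. For $E_8(a_7)$ it is a sum over the \'etale quintic algebras over $F$.
\end{remark}

\end{document}
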